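\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\boldB}{\mathbf{B}}
\newcommand{\boldD}{\mathbf{D}}
\newcommand{\mean}{\mathfrak{m}}
\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
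\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The AP does not imply the BAP for operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the reduced $\Cstar$-algebras of $\ZZ^2\rtimes \SL_2(\ZZ)$ and of $(\ZZ/2\ZZ)\wr\FF_2$ fail the bounded approximation property (BAP) as Banach spaces, although they, and even their duals, have Grothendieck's approximation property (AP). Hence the AP does not imply the BAP for $\Cstar$-algebras, for duals of $\Cstar$-algebras, or for Fourier algebras. This rests on a rigidity theorem: for a free probability measure preserving action of a weakly amenable group, the predual of the crossed product has the BAP if and only if the crossed product has the weak-$*$ completely bounded approximation property, if and only if the action is weakly compact.

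These results remove complete boundedness from theorems of Haagerup, Ozawa--Popa and Ozawa. We apply them to show that reduced graph products do not preserve the metric approximation property or the BAP, in contrast with Borst's theorem for completely contractive approximations. The same mechanism gives a Banach lattice with the AP and without the BAP.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about finite-rank approximation on operator algebras when the approximating maps are only required to be bounded. A Banach space has the approximation property (AP) if its identity is a limit of finite-rank operators, uniformly on compact sets. It has the bounded approximation property (BAP) if these operators can be taken uniformly bounded, and the metric approximation property (MAP) if they can be taken contractive. Grothendieck \cite{Gro} proved that the AP implies the MAP for separable dual spaces. Enflo \cite{Enf} found a space without the AP, and Figiel and Johnson \cite{FJ} used it to build a space with the AP and without the BAP.

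For $\Cstar$-algebras the subject took its present form when Haagerup \cite{H79} proved that $C_r^*(\FF_2)$ has the MAP. His maps can be chosen completely contractive \cite{DCH}, and most later work concerns the completely bounded and completely contractive approximation properties (CBAP and CCAP). Under a mild assumption on the factors, the CCAP passes to reduced free products, by Ricard and Xu \cite{RX}, and to the reduced graph products of Caspers and Fima \cite{CF}, by Borst \cite{Bor}. For groups the latter result is due to Reckwerdt \cite{Rec}.

These permanence results break down when the scalars are replaced by a commutative coefficient algebra, that is, for crossed products $C(X)\rtimes_r G$ by free products and graph products of groups. Haagerup \cite{H16} showed that $C_r^*(\ZZ^2\rtimes\SL_2(\ZZ))$ fails the CBAP. Ozawa and Popa \cite{OP} and Ozawa \cite{Oz12} traced this to a dynamical property, weak compactness, and obtained the same conclusion for wreath products $H\wr G$ with $H$ non-trivial and $G$ non-amenable. Weak compactness is also the route by which approximation properties enter the theorems of \cite{OP} on Cartan subalgebras, and such applications are a main motivation in \cite{Bor}.

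These arguments need complete boundedness, as do those of Lafforgue and de la Salle \cite{LdlS}, and they do not say whether the underlying Banach spaces have the BAP. Negative results on that level have been hard to obtain, see \cite{Liao} and \cite[Section 2.2]{dlS}. The classical one is Szankowski's theorem that $B(\ell_2)$ fails the AP \cite{Sz81}. Recent ones concern uncomplemented ideals \cite{ZDT} and the uniform approximation property of noncommutative $L_p$-spaces \cite{HX}. We know of no earlier $\Cstar$-algebra, or predual of a von Neumann algebra, that has the AP and fails the BAP. Our main result shows that familiar algebras do this. We write $A(G)=\calL(G)_*$ for the Fourier algebra.

\begin{thmx}\label{thm:A}
Let $G=\ZZ^2\rtimes \SL_2(\ZZ)$ or $G=(\ZZ/2\ZZ)\wr\FF_2$. Then each of the Banach spaces $C_r^*(G)$, $A(G)$ and $C_r^*(G)^*$ has the AP and fails the BAP.
\end{thmx}

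The AP of the first two spaces is known from the work of Haagerup and Kraus \cite{HK}. What we add is the failure of the BAP, and the AP of the full dual. The third space is relevant to Grothendieck's question whether the AP implies the MAP for all dual spaces. For general Banach spaces a negative answer follows from a recent example of OpenAI on Lipschitz-free spaces \cite{OAI}, together with an observation of Kalton \cite{Kal} (see \cite{God}). We do not use that example. Theorem \ref{thm:A} shows that the answer is negative even for duals of separable exact $\Cstar$-algebras.

The failure of the BAP comes from a general phenomenon. The following theorem removes complete boundedness from the weak compactness theorems of \cite{OP,Oz12}, in the case of group measure space algebras.

\begin{thmx}\label{thm:B}
Let $G\curvearrowright (X,\mu)$ be an essentially free probability measure preserving action of a countable group, and put $\calM=L_\infty(X)\rtimes G$. If the Banach space $\calM_*$ has the BAP, then the action is weakly compact. If $G$ is weakly amenable, the following are equivalent:
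\begin{enumerate}
\item $\calM_*$ has the BAP;
\item the action is weakly compact;
\item $\calM$ has the wk-$*$ CBAP, with the same Cowling--Haagerup constant as $G$.
\end{enumerate}
\end{thmx}

So for free actions of graph products of amenable groups, bounded approximations with any constant can be replaced by completely contractive ones. For graph products of general $\Cstar$-algebras, on the other hand, the matrix norms in the theorem of \cite{Bor} cannot be dispensed with.

\begin{thmx}\label{thm:C}
There is a separable unital $\Cstar$-algebra $\boldB$ with a faithful tracial state $\varphi$ such that $M_k(\boldB)$ has the MAP for every $k$, while $*_{v,\Gamma}(\boldB,\varphi)$ fails the BAP for every simple graph $\Gamma$ with at least one edge. In particular $\boldB\otimes_{\min}\boldB$ fails the BAP.
\end{thmx}

Finally, our obstruction has a short commutative version. A Banach lattice without the AP was found by Szankowski \cite{Sz76}, but we know of no earlier lattice that separates the AP from the BAP.

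\begin{thmx}\label{thm:D}
There is a separable Banach lattice $E$ such that $E$ and $E^*$ have the AP and fail the BAP.
\end{thmx}

We describe the method. As in \cite{OP}, a finite-rank map $T$ is studied through the functionals $a\otimes f\mapsto \tau(T(a)f)$, and these are bounded because $f$ ranges over a commutative algebra. In Section \ref{sec:states} we cut them down to the germ of the diagonal. By freeness the translates of this germ are orthogonal, so the algebra itself supplies the matrix coefficients that would otherwise come from complete boundedness. The underlying principle is that bounded Schur multipliers are completely bounded, see \cite{Smi}. We obtain Herz--Schur multipliers on $G$, and we average them with the invariant mean on weakly almost periodic functions, which was used for such multipliers in \cite{HKn}. Section \ref{sec:BAP} deduces Theorem \ref{thm:B} and the negative half of Theorem \ref{thm:A}. Section \ref{sec:dual} proves the positive half. It combines the word-length projections and the radial semigroup of \cite{H79,RX,Bor} with the geometric mean of Pusz and Woronowicz \cite{PW}, and with the Akemann--Ostrand phenomenon \cite{AO} in the form used by Ozawa \cite{Oz04}. Theorems \ref{thm:C} and \ref{thm:D} are proved in Sections \ref{sec:graph} and \ref{sec:lattice}.

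We leave open whether the BAP implies the MAP for $\Cstar$-algebras, and whether the BAP is preserved by reduced free products, which is the case not covered by Theorem \ref{thm:C}.

\section{Preliminaries}

Our general reference for operator algebras is \cite{BO}. Groups are discrete, and finite-rank maps are always bounded.

\subsection*{Approximation properties}
A Banach space $E$ has the $C$-BAP if there is a net of finite-rank maps of norm at most $C$ that converges pointwise to $\Id_E$. By convexity, pointwise weak convergence is enough. The AP and the BAP are isomorphic invariants and pass to complemented subspaces and finite direct sums. If $E^*$ has the AP or the BAP, then so does $E$. All $L_1$-spaces have the MAP. For these facts see \cite{Cas}.

\begin{lemma}\label{lem:factor}
Suppose that $\Id_E$ is the pointwise limit of a bounded net of operators $S_j$, each of which factors through a space with the AP. Then $E$ has the AP.
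\end{lemma}
\begin{proof}
Let $K\subseteq E$ be compact. The net converges uniformly on $K$. Write $S_j=VU$ with $U:E\to Z$ and $V:Z\to E$, where $Z$ has the AP. If $T$ is a finite-rank map close to $\Id_Z$ on $U(K)$, then $VTU$ is close to $S_j$ on $K$.
\end{proof}

A von Neumann algebra $\calM$ has the wk-$*$ CBAP if its identity is the pointwise weak-$*$ limit of normal finite-rank maps with uniformly bounded cb-norms. The infimum of the bounds is the Cowling--Haagerup constant $\Lambda(\calM)$, and the wk-$*$ CCAP is the case $\Lambda(\calM)=1$. Taking preadjoints shows that the wk-$*$ CBAP implies the BAP of $\calM_*$.

\subsection*{Herz--Schur multipliers}
For $\phi:G\to\CC$ let $\|\phi\|_{B_2}$ be the least $C$ such that
\begin{equation}\label{eq:B2}
\Big|\sum_{g,h\in F}\xi_g\eta_h\, m_{g,h}\,\phi(gh^{-1})\Big|\le C\|\xi\|_2\|\eta\|_2\|m\|
\end{equation}
for all finite $F\subseteq G$, all $\xi,\eta\in\ell_2(F)$ and all matrices $m\in M_F(\CC)$. The functions for which this is finite form the space $B_2(G)$. Its norm is translation invariant and its closed balls are closed under pointwise limits.

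On a reduced or von Neumann crossed product by $G$, the map $m_\phi(au_g)=\phi(g)au_g$ has cb-norm at most $\|\phi\|_{B_2}$. It is normal in the von Neumann case, and it is u.c.p.\ if $\phi$ is positive definite with $\phi(e)=1$. The group is weakly amenable if $1$ is the pointwise limit of finitely supported functions that are bounded in $B_2(G)$. The infimum $\Lambda(G)$ of the bounds equals $\Lambda(\calL(G))$, see \cite[Section 12.3]{BO}.

\begin{lemma}\label{lem:mean}
There is a state $\mean$ on $\ell_\infty(G)$ with the following properties.
\begin{enumerate}[(i)]
\item $\mean_g\,\phi(gk)=\mean_g\,\phi(g)$ for all $\phi\in B_2(G)$ and $k\in G$.
\item If $(\phi_g)_{g\in G}$ is bounded in $B_2(G)$, then $h\mapsto \mean_g\,\phi_g(h)$ lies in $B_2(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every $\phi\in B_2(G)$ has the form $\phi(gh^{-1})=\langle a(g),b(h)\rangle$ for bounded maps $a,b$ into a Hilbert space \cite[Appendix D]{BO}. Its right translates therefore form a relatively weakly compact subset of $\ell_\infty(G)$, that is, $\phi$ is weakly almost periodic. By Ryll-Nardzewski's theorem the weakly almost periodic functions carry a two-sided invariant mean \cite[Section 3.1]{Gre}. Any extension to a state on $\ell_\infty(G)$ satisfies (i). Part (ii) holds because $\mean$ is a weak-$*$ limit of finitely supported probability measures.
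\end{proof}

\subsection*{Standard forms}
Let $(\calM,\calH,J,P)$ be the standard form of a von Neumann algebra \cite{H75}. We write $\xi b=Jb^*J\xi$, and $\xi_\omega\in P$ for the vector that represents a positive normal functional $\omega$. The cone $P$ spans $\calH$, and $\|\xi_\omega-\xi_\rho\|^2\le\|\omega-\rho\|$. The sesquilinear form
\[
Q_{\omega,\rho}(a,b)=\langle a\xi_\omega b^*,\xi_\rho\rangle
\]
on $\calM$ is positive semidefinite.

Now let $\calM=\calA^{**}$ for a unital $\Cstar$-algebra $\calA$. Then the restriction of $Q_{\omega,\rho}$ to $\calA$ is the geometric mean, in the sense of \cite{PW}, of the forms $a\mapsto\omega(a^*a)$ and $a\mapsto\rho(aa^*)$; see \cite{Yam}. Writing the geometric mean as an integral of parallel sums, this says that for $a\in\calA$
\begin{equation}\label{eq:PW}
Q_{\omega,\rho}(a,a)=\frac1\pi\int_0^\infty\inf_{b\in\calA}\big\{\omega(b^*b)+t\rho((a-b)(a-b)^*)\big\}\,\frac{dt}{t^{3/2}}.
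\end{equation}

\begin{lemma}\label{lem:PW}
Let $\omega,\rho$ be states on a unital $\Cstar$-algebra $\calA$.
\begin{enumerate}[(i)]
\item If sequences of states $\omega_n,\rho_n$ converge weak-$*$ to $\omega,\rho$, then
\[
\limsup_n Q_{\omega_n,\rho_n}(a,a)\le Q_{\omega,\rho}(a,a)\qquad(a\in\calA).
\]
\item If u.c.p.\ maps $T_n$ on $\calA$ converge pointwise in norm to the identity and $\omega_n=\omega\circ T_n$, then $Q_{\omega_n,\omega_n}(a,b)\to Q_{\omega,\omega}(a,b)$ for all $a,b\in\calA$.
\end{enumerate}
\end{lemma}
\begin{proof}
The infimum in \eqref{eq:PW} is upper semicontinuous in $(\omega,\rho)$ and at most $\|a\|^2\min(1,t)$. So (i) follows from Fatou's lemma. The Kadison--Schwarz inequality and \eqref{eq:PW} give $Q_{\omega_n,\omega_n}(a,a)\ge Q_{\omega,\omega}(T_na,T_na)$, and the right side tends to $Q_{\omega,\omega}(a,a)$. With (i) and polarization this proves (ii).
\end{proof}

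\section{Invariant states from bounded finite-rank maps}\label{sec:states}

Throughout this section $G$ is a countable group with an essentially free measure preserving action on a standard probability space $(X,\mu)$. Put $D=L_\infty(X)$ and $\calM=D\rtimes G$, with canonical unitaries $v_g$ and trace $\tau$, and write $\alpha_g(f)=v_gfv_g^*$ for $f\in D$.

We want to treat $\calM$, reduced crossed products, and algebras that surject onto them, all at once. So we fix a unital $\Cstar$-algebra $\calB$, a unitary representation $g\mapsto u_g$ of $G$ in $\calB$, and a unital $*$-homomorphism $q:\calB\to\calM$ such that
\begin{equation}\label{eq:cover}
q(u_g)=v_g\quad(g\in G),\qquad q(\calB)\cap D\text{ is weak-$*$ dense in }D.
\end{equation}
Let $\widetilde\calB$ be a von Neumann algebra that contains $\calB$ as a unital subalgebra, and set
\[
\calR_0=\calB\otimes_{\min}D\ \subseteq\ \calR=\widetilde\calB\,\overline\otimes\, D.
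\]
We write $u_g$ for $u_g\otimes1$, $\alpha_g$ for $\Id\otimes\alpha_g$, and $\hat f$ for the central element $1\otimes f$. The diagonal action on $\calR$ is $\beta_g=\Ad(u_g)\circ\alpha_g$. Automorphisms and functionals are extended normally to biduals, and we regard $\calR_0^{**}$ as a subalgebra of $\calR^{**}$. The aim of the section is the following result.

\begin{theorem}\label{thm:state}
Suppose that there is a net of normal finite-rank maps $T_j:\widetilde\calB\to\calM$ with $\|T_j\|\le C$ such that $T_j(a)\to q(a)$ weak-$*$ for all $a\in\calB$. Then there is a $\beta$-invariant state $\psi$ on $\calR$ with
\begin{equation}\label{eq:diagonal}
\psi(a\otimes f)=\int_X q(a)f\,d\mu\qquad(a\in q^{-1}(D),\ f\in D).
\end{equation}
\end{theorem}

\subsection{The projection $z$}
Call an element \emph{simple} if it has the form $\sum_i a_i\otimes p_i$, where $(p_i)$ is a finite partition of unity by non-zero projections of $D$. Its norm is $\max_i\|a_i\|$. The simple elements with $a_i\in\calB$ form a norm-dense $*$-subalgebra of $\calR_0$, and those with $a_i\in\widetilde\calB$ form a weak-$*$ dense $*$-subalgebra of $\calR$. Testing on simple elements shows that
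\[
\omega_0(a\otimes f)=\tau(q(a)f)
\]
defines a state on $\calR_0$. Let $z\in\calR_0^{**}$ be its support projection. Thus for $c\in\calR_0^{**}$ we have $cz=0$ if and only if $\omega_0(c^*c)=0$.

\begin{lemma}\label{lem:z}
The following hold.
\begin{enumerate}[(i)]
\item $\beta_g(z)=z$ for all $g\in G$.
\item If $a\in\calB$ and $f=q(a)\in D$, then $(a\otimes 1)z=z(a\otimes 1)=\hat fz$.
\item The projections $u_gzu_g^*$, $g\in G$, are mutually orthogonal.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds because $\omega_0$ is $\beta$-invariant. For (ii), the element $c=a\otimes1-\hat f$ satisfies $\omega_0(c^*c)=\omega_0(cc^*)=0$.

For (iii), let $g\ne e$ and $w=zu_gz$. We must show $w=0$. For $a$ and $f$ as in (ii),
\[
\hat fw=z(a\otimes1)u_gz=zu_g(u_g^*au_g\otimes1)z=\widehat{\alpha_g^{-1}(f)}\,w.
\]
The positive functional $k\mapsto\omega_0(\hat kw^*w)$ on $D$ is dominated by $\mu$, so it has a density $d\in D$. The displayed identity gives $d\cdot(f-\alpha_g^{-1}(f))=0$ for all $f\in q(\calB)\cap D$, and then for all $f\in D$ by \eqref{eq:cover}. Since the action is essentially free, $d=0$. Hence $\omega_0(w^*w)=0$ and $w=wz=0$.
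\end{proof}

\subsection{The functionals $\omega_{g,h}$}
From now on we assume the hypothesis of Theorem \ref{thm:state}.

\begin{lemma}\label{lem:Omega}
There are functionals $\Omega_{g,h}\in\calR^*$, for $g,h\in G$, such that:
\begin{enumerate}[(i)]
\item $\Omega_{gk,hk}=\Omega_{g,h}\circ\alpha_k$ for all $k\in G$;
\item $\Omega_{g,h}(u_gcu_h^*)=\omega_0(c)$ for all $c\in\calR_0^{**}$;
\item for finitely supported $\xi,\eta:G\to\CC$, projections $p\in D$ and $y\in\calR^{**}$,
\[
\Big|\sum_{g,h}\xi_g\eta_h\,\Omega_{g,h}(\hat py)\Big|\le C\mu(p)\|\xi\|_2\|\eta\|_2\|y\|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $T_j$ is normal and of finite rank, the formula
\[
\Omega^j_{g,h}(a\otimes f)=\tau\big(T_j(a)\,v_hfv_g^*\big)
\]
defines a finite sum of products of normal functionals, hence a normal functional on $\calR$. These functionals satisfy (i).

Put $r=\sum_h\eta_hv_h$ and $s=\sum_g\xi_gv_g^*$. For a projection $p'\in D$ the elements $v_hp'$ are orthogonal in $L_2(\calM)$, and so are the elements $p'v_g^*$. Therefore
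\[
\|rp's\|_1\le\|rp'\|_2\|p's\|_2=\mu(p')\|\xi\|_2\|\eta\|_2.
\]
For a simple element $y=\sum_ia_i\otimes p_i$ it follows that
\[
\Big|\sum_{g,h}\xi_g\eta_h\,\Omega^j_{g,h}(\hat py)\Big|
=\Big|\sum_i\tau\big(T_j(a_i)\,rpp_is\big)\Big|\le C\mu(p)\|\xi\|_2\|\eta\|_2\|y\|.
\]
By Kaplansky's density theorem this holds for all $y\in\calR$. In particular $\|\Omega^j_{g,h}\|\le C$, so after passing to a subnet each $\Omega^j_{g,h}$ has a weak-$*$ limit $\Omega_{g,h}\in\calR^*$. The limits satisfy (i) and (iii) on $\calR$, and hence on $\calR^{**}$. Finally, for $a\in\calB$ and $f\in D$,
\[
\Omega_{g,h}(u_gau_h^*\otimes f)=\tau\big(v_gq(a)v_h^*\,v_hfv_g^*\big)=\omega_0(a\otimes f).
\]
This gives (ii) on $\calR_0$, and hence on $\calR_0^{**}$.
\end{proof}

Let $\calC=z\calR^{**}z$. By Lemma \ref{lem:z}(i) the action $\beta$ restricts to $\calC$. We define functionals on $\calC$ by
\[
\omega_{g,h}(c)=\Omega_{g,h}(u_gcu_h^*).
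\]
Since $\alpha_k$ fixes every $u_g$, Lemma \ref{lem:Omega}(i) gives
\begin{equation}\label{eq:equivariance}
\omega_{gk,hk}=\omega_{g,h}\circ\beta_k.
\end{equation}
By parts (ii) and (iii) of that lemma, for projections $p\in D$ and $c\in\calC$,
\begin{equation}\label{eq:marginal}
\omega_{g,h}(\hat pz)=\mu(p),\qquad|\omega_{g,h}(\hat pc)|\le C\mu(p)\|c\|.
\end{equation}
The next lemma takes the place of complete boundedness.

\begin{lemma}\label{lem:HS}
Let $c\in\calC$. As a function of either variable, with the other one fixed, $\omega_{g,h}(c)$ lies in $B_2(G)$ and has norm at most $C\|c\|$.
\end{lemma}
\begin{proof}
Let $F\subseteq G$ be finite, let $\xi,\eta\in\ell_2(F)$ and let $[c_{g,h}]\in M_F(\calC)$. We first show that
\begin{equation}\label{eq:matrix}
\Big|\sum_{g,h\in F}\xi_g\eta_h\,\omega_{g,h}(c_{g,h})\Big|\le C\|\xi\|_2\|\eta\|_2\,\big\|[c_{g,h}]\big\|.
\end{equation}
For signs $\varepsilon,\varepsilon'\in\{\pm1\}^F$ put
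\[
y=\sum_{g,h\in F}\varepsilon_g\varepsilon_h'\,u_gc_{g,h}u_h^*\in\calR^{**}.
\]
By Lemma \ref{lem:z}(iii) the rows $(\varepsilon_gu_gz)_{g\in F}$ and $(\varepsilon'_hu_hz)_{h\in F}$ are contractions, so $\|y\|\le\|[c_{g,h}]\|$. Lemma \ref{lem:Omega}(iii) with $p=1$ gives
\[
\Big|\sum_{k,l\in F}\varepsilon_k\varepsilon'_l\,\xi_k\eta_l\,\Omega_{k,l}(y)\Big|\le C\|\xi\|_2\|\eta\|_2\,\big\|[c_{g,h}]\big\|.
\]
When we average over independent uniform signs, only the terms with $(k,l)=(g,h)$ survive. This proves \eqref{eq:matrix}.

Now let $\phi(g)=\omega_{g,e}(c)$. By \eqref{eq:equivariance}, $\phi(gh^{-1})=\omega_{g,h}(\beta_h^{-1}(c))$. For a scalar matrix $m$, the matrix $[m_{g,h}\beta_h^{-1}(c)]$ is the product of $m$ with a diagonal matrix of norm $\|c\|$. So \eqref{eq:matrix} gives \eqref{eq:B2} with constant $C\|c\|$. In the same way $\phi'(h)=\omega_{e,h}(c)$ satisfies $\phi'(hg^{-1})=\omega_{g,h}(\beta_g^{-1}(c))$, so $\|\phi'\|_{B_2}\le C\|c\|$. The general case follows by translation, because
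\[
\omega_{g,h}(c)=\omega_{gh^{-1},e}(\beta_h(c))=\omega_{e,hg^{-1}}(\beta_g(c)).\qedhere
\]
\end{proof}

\subsection{The invariant state}

\begin{proof}[Proof of Theorem \ref{thm:state}]
With $\mean$ as in Lemma \ref{lem:mean}, define a bounded functional on $\calC$ by
\[
\omega(c)=\mean_h\,\mean_g\,\omega_{g,h}(c).
\]
By Lemma \ref{lem:HS} and Lemma \ref{lem:mean}(ii), both means are applied to elements of $B_2(G)$. Hence \eqref{eq:equivariance} and Lemma \ref{lem:mean}(i) give
\[
\omega(\beta_k(c))=\mean_h\,\mean_g\,\omega_{gk,hk}(c)=\mean_h\,\mean_g\,\omega_{g,hk}(c)=\omega(c).
\]
So $\omega$ is $\beta$-invariant. It also satisfies \eqref{eq:marginal}.

Let $\omega_+$ be the positive part of the hermitian functional $\frac12(\omega+\omega^*)$. It is $\beta$-invariant by uniqueness of the Jordan decomposition. For a projection $p\in D$ the projection $\hat pz$ is central in $\calC$, so
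\[
\omega_+(\hat pz)=\sup\{\operatorname{Re}\omega(c):0\le c\le\hat pz\}.
\]
By \eqref{eq:marginal} this lies between $\mu(p)$ and $C\mu(p)$. Thus $\omega_+(\hat fz)=\int fd\,d\mu$ for some $d\in D$ with $1\le d\le C$, and $d$ is $G$-invariant. Define
\[
\psi(y)=\omega_+\big(\widehat{d^{-1}}\,zyz\big)\qquad(y\in\calR).
\]
This is a $\beta$-invariant state with $\psi(\hat f)=\int f\,d\mu$. Equation \eqref{eq:diagonal} now follows from Lemma \ref{lem:z}(ii).
\end{proof}

\section{The BAP for crossed products}\label{sec:BAP}

We keep the notation of Section \ref{sec:states}. We first prove Theorem \ref{thm:B}, and then combine Theorem \ref{thm:state} with spectral gap.

\subsection{Weak compactness}
The action is \emph{weakly compact} if there is a state $\psi$ on $L_\infty(X\times X)$ that is invariant under the diagonal action and satisfies $\psi(f\otimes f')=\int ff'\,d\mu$ for all $f,f'\in D$. This is the notion of \cite[Section 3]{OP}, stated with an invariant state in place of almost invariant vectors. For profinite actions the implication $(2)\Rightarrow(3)$ below is well known and is used in \cite{OP}.

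\begin{proof}[Proof of Theorem \ref{thm:B}]
$(1)\Rightarrow(2)$, for arbitrary $G$. Take $\calB=\widetilde\calB=\calM$, $u_g=v_g$ and $q=\Id$, and let the $T_j$ be the adjoints of maps that witness the BAP of $\calM_*$. The state of Theorem \ref{thm:state}, restricted to $D\,\overline\otimes\,D$, shows that the action is weakly compact.

$(2)\Rightarrow(3)$. By Day's convexity argument there are probability densities $k_i$ on $X\times X$ that converge weak-$*$ to $\psi$ and satisfy
\[
\|g\cdot k_i-k_i\|_1\to0\quad(g\in G),\qquad\Big\|\int k_i(\,\cdot\,,y)\,d\mu(y)-1\Big\|_1\to0.
\]
After a perturbation that tends to zero in $L_1$, we may assume that $k_i$ is strictly positive and constant on the rectangles of a finite partition of $X$. Dividing by the marginal is another such perturbation, so we may also assume $\int k_i(x,y)\,d\mu(y)=1$ for all $x$. Put $\zeta_i=k_i^{1/2}$. Then $\|g\cdot\zeta_i-\zeta_i\|_2\to0$.

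Let $\iota:\calM\to L_\infty(X\times X)\rtimes G$ be the embedding given by the second coordinate. Let $E_1:L_\infty(X\times X)\rtimes G\to\calM$ be the conditional expectation that integrates out the second coordinate. The maps $\Phi_i(a)=E_1(\zeta_i\,\iota(a)\,\zeta_i)$ are normal and u.c.p., and $\Phi_i(fv_g)=f_iv_g$ with
\[
f_i(x)=\int\zeta_i(x,y)\,\zeta_i(g^{-1}x,g^{-1}y)\,f(y)\,d\mu(y).
\]
So $\Phi_i$ has finite rank on each $Dv_g$. For $f'\in D$ we have $\int f'f_i\,d\mu\to\psi(f'\otimes f)=\int f'f\,d\mu$. As the $f_i$ are uniformly bounded, $f_i\to f$ weak-$*$.

Hence, for finitely supported $\phi$, the maps $\Phi_i\circ m_\phi$ are normal, have finite rank and cb-norm at most $\|\phi\|_{B_2}$, and converge pointwise weak-$*$ to $m_\phi$. Letting $\phi\to1$ boundedly in $B_2(G)$ gives $\Lambda(\calM)\le\Lambda(G)$. The reverse inequality holds because there is a normal conditional expectation onto $\calL(G)$.

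$(3)\Rightarrow(1)$ follows by taking preadjoints.
\end{proof}

Graph products of groups with Cowling--Haagerup constant $1$ again have constant $1$ \cite{Rec,Bor}. So we obtain the following.

\begin{corollary}
Let $G=*_{v,\Gamma}G_v$ be a countable graph product of groups with $\Lambda(G_v)=1$, and let $G\curvearrowright(X,\mu)$ be essentially free and probability measure preserving. Then either $L_\infty(X)\rtimes G$ has the wk-$*$ CCAP, or its predual fails the BAP.
\end{corollary}

\subsection{Actions with spectral gap}
Let $\kappa$ be the Koopman representation on $L_2^0(X)=L_2(X)\ominus\CC1$.

\begin{theorem}\label{thm:gap}
Assume that $G$ is non-amenable and that $\kappa$ is weakly contained in the regular representation. Then $\calM_*$ fails the BAP, and so does every unital $\Cstar$-algebra $\calB$ that admits $u$ and $q$ as in \eqref{eq:cover}.
\end{theorem}
\begin{proof}
Suppose that maps $S_j$ witness the BAP of $\calB$. Then Theorem \ref{thm:state} applies with $\widetilde\calB=\calB^{**}$ and with $T_j$ the normal extension of $q\circ S_j$. If $\calM_*$ has the BAP, it applies with $\calB=\widetilde\calB=\calM$. In both cases we get a $\beta$-invariant state $\psi$ that satisfies \eqref{eq:diagonal}.

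By Day's argument $\psi$ is the weak-$*$ limit of normal states $\psi_i$ with $\|\psi_i\circ\beta_g-\psi_i\|\to0$ for all $g$. The unit vectors $\xi_{\psi_i}\in L_2(\widetilde\calB)\otimes L_2(X)$ are then almost invariant under the canonical implementation of $\beta$. On $L_2(\widetilde\calB)\otimes L_2^0(X)$ this implementation is $\sigma\otimes\kappa$, where $\sigma_g=u_gJu_gJ$. By Fell's absorption principle $\sigma\otimes\kappa$ is weakly contained in the regular representation, so it has no almost invariant vectors. Therefore $\|\xi_{\psi_i}-\eta_i\otimes1\|\to0$ for some unit vectors $\eta_i\in L_2(\widetilde\calB)$.

By \eqref{eq:cover} there is a self-adjoint $a\in\calB$ such that $f=q(a)$ is a non-zero element of $D$ with $\int f\,d\mu=0$. Put $c=a\otimes1-1\otimes f$. Then $\psi(c^2)=0$ by \eqref{eq:diagonal}. But
\[
\psi(c^2)=\lim_i\|a\eta_i\otimes1-\eta_i\otimes f\|^2\ge\|f\|_2^2>0,
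\]
since the two vectors are orthogonal. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:groups}
Suppose that a group $G'$ contains $\ZZ^2\rtimes\SL_2(\ZZ)$, or contains a wreath product $H\wr G$ with $H$ non-trivial and $G$ non-amenable. Then $C_r^*(G')$ and $A(G')$ fail the BAP.
\end{corollary}
\begin{proof}
The reduced $\Cstar$-algebra and the Fourier algebra of a subgroup are complemented in those of $G'$. So we may assume that $G'=N\rtimes G$, where either $N=\ZZ^2$ and $G=\SL_2(\ZZ)$, or $N=\bigoplus_GH$ with $H$ non-trivial cyclic and $G$ countable and non-amenable. Let $X$ be the dual group of $N$ with its Haar measure. Then $C_r^*(G')=C(X)\rtimes_rG$ and $\calL(G')=L_\infty(X)\rtimes G$.

For $g\ne e$ the group $(g-1)N$ is infinite, so the fixed points of $g$ form a closed subgroup of infinite index in $X$. Hence the action is essentially free. The representation $\kappa$ is the permutation representation on $\ell_2(N\setminus\{0\})$. Its stabilizers are cyclic in the first case and finite in the second, so it is weakly contained in the regular representation. Theorem \ref{thm:gap} applies.
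\end{proof}

For example, let $W$ be a non-amenable right-angled Coxeter group. Then $C_r^*(W)$ is a reduced graph product of two-dimensional algebras and has the CCAP, whereas $C(\{0,1\}^W)\rtimes_rW$ does not even have the BAP.

\section{The AP for duals of crossed products by free groups}\label{sec:dual}

In this section $\FF$ is a free group of finite rank that acts on a separable unital commutative $\Cstar$-algebra $\boldD$. The action is arbitrary. We put $\calA=\boldD\rtimes_r\FF$, with canonical unitaries $u_g$, and we show that $\calA^*$ has the AP.

Let $\calM$ be the von Neumann crossed product of $\boldD^{**}$ by $\FF$, with conditional expectation $E:\calM\to\boldD^{**}$. It contains $\calA$ as a weak-$*$ dense subalgebra, so
\begin{equation}\label{eq:split}
\calA^{**}=\calM\oplus\calN,\qquad\calA^*=\calM_*\oplus_1\calN_*
\end{equation}
for a von Neumann algebra $\calN$. The standard form of $\calA^{**}$ splits accordingly as $\calH_\calM\oplus\calH_\calN$. We use the usual description of the standard form of a crossed product:
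\[
\calH_\calM=\bigoplus_{g\in\FF}u_g\calK.
\]
Here $\calK\cong L_2(\boldD^{**})$ is a $\boldD^{**}$-sub-bimodule with $u_g\calK=\calK u_g$. Every unit vector of $\calK$ has the form $w\xi_{\nu\circ E}$, with $\nu$ a state on $\boldD$ and $w\in\boldD^{**}$ a unitary. Let $e_g$ be the projection onto $u_g\calK$.

Let $\calP_d$ be the multiplier given by the indicator function of the words of length $d$. Then $\|\calP_d\|_{cb}=O(d)$, and for $0<r<1$ the map
\[
\calT_r=\sum_{d\ge0}r^d\calP_d
\]
is u.c.p., both on $\calA$ and on $\calM$. See \cite{H79} and \cite[Section 12.3]{BO}; the corresponding facts for free products and graph products are in \cite{RX,Bor}. The series converges in cb-norm.

\subsection{The summand $\calM$}

\begin{proposition}\label{prop:M}
The space $\calM_*$ has the AP.
\end{proposition}
\begin{proof}
Truncating the maps $\calT_r$ gives finitely supported functions $\phi_n\to1$ with $\sup_n\|m_{\phi_n}\|<\infty$. The functionals $x\mapsto\nu(E(xu_g^*))$, for $\nu\in\boldD^*$ and $g\in\FF$, separate the points of $\calM$, so they span a dense subspace of $\calM_*$. The preadjoint of $m_{\phi_n}$ multiplies such a functional by $\phi_n(g)$. Hence the preadjoints converge pointwise to the identity. Each of them factors through a finite direct sum of copies of the $L_1$-space $\boldD^*$, so Lemma \ref{lem:factor} applies.
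\end{proof}

\subsection{The summand $\calN$}
Multipliers cannot be used in this way on $\calN_*$, since finitely supported ones map it into $\calM_*$. We use this very fact to show that $\calN$ is semidiscrete.

\begin{lemma}\label{lem:escape}
Let $\omega\in\calN_*$ be a state. There are unit vectors $\xi_n\in\calH_\calM$ such that
\begin{enumerate}[(i)]
\item $\langle a\xi_nb,\xi_n\rangle\to\langle a\xi_\omega b,\xi_\omega\rangle$ for all $a,b\in\calA$;
\item $\|e_g\xi_n\|\to0$ for all $g\in\FF$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $r_n\uparrow1$, and consider the states $\omega_n=\omega\circ\calT_{r_n}$ on $\calA$ and the vectors $\xi_n=\xi_{\omega_n}$. For $x\in\calA$ we have
\[
\omega(\calP_d(x))=\sum_{|g|=d}\omega\big(E(xu_g^*)u_g\big),
\]
and each functional $f\mapsto\omega(fu_g)$ on $\boldD$ extends normally to $\boldD^{**}$. So $\omega\circ\calP_d\in\calM_*$. By norm convergence $\omega_n\in\calM_*$, that is, $\xi_n\in\calH_\calM$. Part (i) is Lemma \ref{lem:PW}(ii).

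Let $\delta_n$ be the supremum of $\langle\xi_n,\xi_{\nu\circ E}\rangle$ over all states $\nu$ on $\boldD$. We claim that $\delta_n\to0$. If not, then along a subsequence there are states $\nu_n$ converging weak-$*$ to a state $\nu$, with $\langle\xi_n,\xi_{\nu_n\circ E}\rangle$ bounded away from zero. Lemma \ref{lem:PW}(i) with $a=1$ then gives $\langle\xi_\omega,\xi_{\nu\circ E}\rangle>0$. This is impossible, because $\xi_\omega\in\calH_\calN$ and $\xi_{\nu\circ E}\in\calH_\calM$.

Every unit vector of $u_g\calK$ is of the form $a^*\xi_{\nu\circ E}$ for a unitary $a\in\calM$ and a state $\nu$. The Cauchy--Schwarz inequality for $Q=Q_{\omega_n,\nu\circ E}$ gives
\[
|\langle\xi_n,a^*\xi_{\nu\circ E}\rangle|^2=|Q(a,1)|^2\le Q(a,a)\,Q(1,1)\le\delta_n.
\]
So $\|e_g\xi_n\|^2\le\delta_n$, which proves (ii).
\end{proof}

\begin{proposition}\label{prop:N}
The von Neumann algebra $\calN$ is semidiscrete. In particular $\calN_*$ has the MAP.
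\end{proposition}
\begin{proof}
1) We construct a representation of $\calA\otimes_{\min}\calA^{\op}$. Fix a free ultrafilter on $\mathbb{N}$. Let $\calH_\infty$ be the subspace of the ultrapower of $\calH_\calM$ on which all the projections $e_g$ vanish. The left and right actions of $\boldD$ commute with the $e_g$, and those of $\FF$ permute them. So $\calH_\infty$ is an $\calA$-bimodule.

A function $\chi\in\ell_\infty(\FF)$ acts on $\calH_\calM$ as $\sum_g\chi(g)e_g$, and thereby acts on $\calH_\infty$. On $\calH_\infty$ the ideal $c_0(\FF)$ acts as zero. Hence we get a representation on $\calH_\infty$ of
\[
C(\partial\FF)=C(\FF\cup\partial\FF)/c_0(\FF),
\]
where $\partial\FF$ is the boundary of the Cayley tree. It commutes with both actions of $\boldD$ and is covariant for the left action of $\FF$. For $\chi\in C(\FF\cup\partial\FF)$ and $k\in\FF$, the function $g\mapsto\chi(gk)-\chi(g)$ lies in $c_0(\FF)$. So the representation also commutes with the right action of $\FF$.

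The action of $\FF$ on $\partial\FF$ is amenable. Therefore the full crossed product $\widetilde\calA=(\boldD\otimes C(\partial\FF))\rtimes\FF$ is nuclear and equals the reduced one \cite[Theorem 4.3.4 and Section 5.1]{BO}. In particular it contains $\calA$, so $\calA$ is exact. We have extended the left action of $\calA$ on $\calH_\infty$ to a representation of $\widetilde\calA$ that commutes with the right action. Thus the representation of the algebraic tensor product $\calA\odot\calA^{\op}$ on $\calH_\infty$ is continuous for the minimal norm.

2) We transfer this to $\calH_\calN$. For a state $\omega\in\calN_*$, the sequence of Lemma \ref{lem:escape} defines a vector of $\calH_\infty$ with the same vector state on $\calA\odot\calA^{\op}$ as $\xi_\omega$. So $\xi_\omega$ is annihilated by the kernel of $\calA\otimes_{\max}\calA^{\op}\to\calA\otimes_{\min}\calA^{\op}$. These vectors span $\calH_\calN$. Hence $\calA\otimes_{\min}\calA^{\op}$ acts on $\calH_\calN$.

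3) Exact $\Cstar$-algebras have property C \cite[Theorem 9.3.1]{BO}. This says in particular that the canonical binormal map
\[
\calA^{**}\odot(\calA^{\op})^{**}\to(\calA\otimes_{\min}\calA^{\op})^{**}
\]
is continuous for the minimal norm. By 2), so is the product representation of $\calN\odot\calN'$ on $\calH_\calN$. By the theorem of Effros and Lance \cite{EL}, $\calN$ is semidiscrete: its identity is the pointwise weak-$*$ limit of normal finite-rank u.c.p.\ maps. Taking preadjoints gives the MAP for $\calN_*$.
\end{proof}

Together with \eqref{eq:split}, the two propositions give the following.

\begin{theorem}\label{thm:dual}
For every action of a free group $\FF$ of finite rank on a compact metrizable space $Y$, the dual of $C(Y)\rtimes_r\FF$ has the AP.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $G=(\ZZ/2\ZZ)\wr\FF_2$ we have $C_r^*(G)=C(\{0,1\}^{\FF_2})\rtimes_r\FF_2$. The group $\SL_2(\ZZ)$ contains $\FF_2$ with finite index. So for $G=\ZZ^2\rtimes\SL_2(\ZZ)$, the decomposition into cosets shows that $C_r^*(G)$ is, as a Banach space, a finite direct sum of copies of $C(\TT^2)\rtimes_r\FF_2$. In both cases $C_r^*(G)^*$ has the AP by Theorem \ref{thm:dual}. Hence so do $C_r^*(G)$ and the complemented subspace $A(G)\subseteq C_r^*(G)^*$.

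By Corollary \ref{cor:groups}, $C_r^*(G)$ and $A(G)$ fail the BAP. Therefore $C_r^*(G)^*$ fails it too.
\end{proof}

\section{The BAP is not preserved under graph products}\label{sec:graph}

We now prove Theorem \ref{thm:C}. The algebra $\boldB$ is an extension of $C_r^*(\FF_3)$ of the kind studied by Haagerup and Thorbj{\o}rnsen \cite{HT}. The use of an invariant vector for $w\otimes\overline w$ goes back to Wassermann \cite{Was}.

By \cite{HT} there are unitary representations $w_n$ of $\FF_3$ on $\CC^{N_n}$ with $\|w_n(x)\|\to\|\lambda(x)\|$ for all $x\in\CC[\FF_3]$. Since $C_r^*(\FF_3)$ has a unique tracial state \cite{Pow}, the normalized traces satisfy $\tr w_n(g)\to0$ for $g\ne e$. By \cite{Choi} there are finite-dimensional unitary representations $\pi_n$ with $\limsup_n\|\pi_n(x)\|=\|x\|$ for all $x\in C^*(\FF_3)$.

The $w_l$ define a $*$-homomorphism from $C_r^*(\FF_3)$ to $\prod_l M_{N_l}/\bigoplus_l M_{N_l}$, and this is completely contractive. So for fixed $n$, Fell's principle gives
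\[
\limsup_l\|(\pi_n\otimes w_l)(x)\|\le\|(\pi_n\otimes\lambda)(x)\|=\|\lambda(x)\|.
\]
After replacing $(w_n)$ by a subsequence, the representations $\sigma_n=(\pi_n\otimes w_n)\oplus\overline{w_n}$ therefore satisfy $\|\sigma_n(x)\|\to\|\lambda(x)\|$ for all $x\in\CC[\FF_3]$.

Let $d_n=\dim\sigma_n$. Let $\boldB\subseteq\prod_nM_{d_n}$ be the $\Cstar$-algebra generated by the unitaries $\sigma(g)=(\sigma_n(g))_n$ and the ideal $I=\bigoplus_nM_{d_n}$. Then $\boldB/I=C_r^*(\FF_3)$, and $\varphi=\sum_{n\geq1}2^{-n}\tr_{d_n}$ is a faithful tracial state on $\boldB$.

\begin{proposition}\label{prop:MAP}
For every $k$ the algebra $M_k(\boldB)$ has the MAP.
\end{proposition}
\begin{proof}
Let $\theta$ be the quotient map from $M_k(\boldB)$ onto $M_k(C_r^*(\FF_3))$. The latter algebra has the MAP by \cite{DCH}. Let $S$ be a finite-rank contraction on it, and let $L$ be a linear right inverse of $\theta$ on the range of $S$. Let $p_l$ be the central projection onto the first $l$ blocks. Then $\|(1-p_l)x\|\to\|\theta(x)\|$, uniformly on compact sets. So the finite-rank maps
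\[
T_l(x)=p_lx+(1-p_l)LS\theta(x)
\]
satisfy $\|T_l\|\to1$ and $\|T_l(x)-x\|\to\|S\theta(x)-\theta(x)\|$. It remains to normalize $T_l$ and let $S$ tend to the identity.
\end{proof}

\begin{proposition}\label{prop:square}
The algebra $\boldB\otimes_{\min}\boldB$ fails the BAP.
\end{proposition}
\begin{proof}
Define an isometry from the space $H_n$ of $\pi_n$ to the space of $\sigma_n\otimes\sigma_n$ by
\[
V_n\xi=N_n^{-1/2}\sum_{i=1}^{N_n}(\xi\otimes e_i)\otimes\overline{e_i}.
\]
Then
\[
V_n^*(\sigma_n(g)\otimes\sigma_n(h))V_n=\tr\big(w_n(h^{-1}g)\big)\,\pi_n(g).
\]
Compressing the $(n,n)$-th block by $V_n$ gives a u.c.p.\ map
\[
\Theta:\boldB\otimes_{\min}\boldB\to\prod_nB(H_n)\Big/\bigoplus_nB(H_n).
\]
The $\pi_n$ embed $C^*(\FF_3)$ in the algebra on the right. The map $\Theta$ vanishes on $I\otimes\boldB+\boldB\otimes I$. It sends $\sigma(g)\otimes\sigma(h)$ to $g\in C^*(\FF_3)$ if $g=h$, and to $0$ otherwise. So $\Theta$ takes values in $C^*(\FF_3)$ and is a left inverse of the $*$-homomorphism $g\mapsto\sigma(g)\otimes\sigma(g)$. Thus $C^*(\FF_3)$ is complemented in $\boldB\otimes_{\min}\boldB$.

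The group $\FF_3=\ZZ*\FF_2$ maps onto $\ZZ\wr\FF_2$ by a homomorphism that is the identity on $\FF_2$. So $\calB=C^*(\FF_3)$ satisfies \eqref{eq:cover} for the Bernoulli action of $\FF_2$ on $\TT^{\FF_2}$. We saw in the proof of Corollary \ref{cor:groups} that Theorem \ref{thm:gap} applies to this action. Hence $\calB$ fails the BAP, and so does $\boldB\otimes_{\min}\boldB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The two vertex algebras of an edge of $\Gamma$ generate a copy of $\boldB\otimes_{\min}\boldB$ in the reduced graph product, and there is a conditional expectation onto this copy \cite{CF}. Now apply Propositions \ref{prop:MAP} and \ref{prop:square}.
\end{proof}

\section{A Banach lattice with the AP and without the BAP}\label{sec:lattice}

In this section scalars are real. We repeat the localization and the averaging over signs of Lemma \ref{lem:HS}, with a lattice norm in place of the matrix norm. This gives a quantitative bound, and the proof does not depend on Sections \ref{sec:states}--\ref{sec:graph}.

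Let $n\ge2$, let $S$ be a free basis of $\FF_n$, and let $\FF_n$ act by shifts on $X=\{0,1\}^{\FF_n}$ with the uniform product measure $\mu$. As in the proof of Corollary \ref{cor:groups}, this action is essentially free and $\kappa$ is weakly contained in the regular representation. Let $E_n$ be the space $C(X)$ with the lattice norm
\[
\|f\|_{E_n}=\max_{x\in X}\sum_{s\in S}|f(sx)|.
\]
Since $\|f\|_\infty\le\|f\|_{E_n}\le n\|f\|_\infty$, the space $E_n$ has the $n$-BAP. This is the right order.

\begin{proposition}\label{prop:lattice}
If $E_n$ has the $C$-BAP, then $C\ge n/16$.
\end{proposition}
\begin{proof}
1) We fix partitions and an approximating map. Let $R=S^{-1}SS^{-1}S\setminus\{e\}$. The points fixed by no element of $R$ form an open set of full measure. So there is a clopen set $X_0$ with $\mu(X_0)\ge\frac12$ that is a finite disjoint union of clopen sets $U$ with $rU\cap U=\emptyset$ for all $r\in R$. Let $\delta>0$. Choose a finite clopen partition $\calV$ of $X$ into cells of measure at most $\delta$, such that each set $sU$ is a union of cells.

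Let $T$ be a finite-rank map on $E_n$ with $\|T\|\le C$ and $\|T1_V-1_V\|_\infty\le\frac12$ for all $V\in\calV$. Write $Tf(x)=\int f\,d\omega_x$. The signed measures $\omega_x$ vary continuously in a finite-dimensional space. They are therefore all absolutely continuous with respect to one quasi-invariant probability measure $\nu$. Let $m_x$ be the normalized restriction of $|\omega_x|$ to the cell that contains $x$. Then $m_x\le2|\omega_x|$. For $s\in S$ put $m_x^s=(s^{-1})_*m_{sx}$. If $x\in U$, then $m_x^s$ is a probability measure on $U$.

2) We show that for $x\in U$ the supremum of these measures satisfies
\begin{equation}\label{eq:sup}
\Big\|\bigvee_{s\in S}m_x^s\Big\|\le2C.
\end{equation}
Let $f_s\in C(X)$ be supported in $U$, with $\sum_s|f_s|\le1$. For signs $\varepsilon_s$ put $f=\sum_s\varepsilon_s\,f_s\circ s^{-1}$. For $y\in X$ we have
\[
\sum_{t\in S}|f(ty)|\le\sum_{s,t\in S}|f_s(s^{-1}ty)|.
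\]
By the choice of $R$, all pairs $(s,t)$ with $s^{-1}ty\in U$ have the same product $s^{-1}t$. So the non-zero terms are evaluated at one point, and each $s$ occurs at most once. Hence $\|f\|_{E_n}\le1$ and $|\sum_t\varepsilon_t\,Tf(tx)|\le C$. Averaging over the signs gives
\[
\Big|\sum_{s\in S}\int f_s\;d\big((s^{-1})_*\omega_{sx}\big)\Big|\le C.
\]
The supremum of the left side over all such families $(f_s)$ is the mass that $\bigvee_s(s^{-1})_*|\omega_{sx}|$ gives to $U$. This proves \eqref{eq:sup}.

3) We use the spectral gap. Define a unit vector in $L_2(\mu)\otimes L_2(\nu)$ by $\zeta(x,\cdot)=(dm_x/d\nu)^{1/2}$. Let $\pi$ be the tensor product of the two Koopman representations, and put $\zeta_s=\pi(s)^{-1}\zeta$. Then $\zeta_s(x,\cdot)=(dm^s_x/d\nu)^{1/2}$. The function $\eta=1_{X_0\times X}\max_s\zeta_s$ satisfies $\langle\zeta_s,\eta\rangle\ge\mu(X_0)$ for all $s$, and $\|\eta\|^2\le2C\mu(X_0)$ by \eqref{eq:sup}. Therefore
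\[
\Big\|\frac1n\sum_{s\in S}\zeta_s\Big\|\ge\Big(\frac{\mu(X_0)}{2C}\Big)^{1/2}\ge\frac1{2\sqrt C}.
\]
On the other hand, $\zeta(x,y)$ vanishes unless $x$ lies in the cell of $y$. By the Cauchy--Schwarz inequality, the component of $\zeta$ in $1\otimes L_2(\nu)$ has norm at most $\sqrt\delta$. On the orthogonal complement $\pi$ is weakly contained in the regular representation, by Fell's principle, and $\|\sum_{s\in S}\lambda(s)^{-1}\|\le2\sqrt n$ by \cite{H79}. Hence
\[
\frac1{2\sqrt C}\le\sqrt\delta+\frac2{\sqrt n}.
\]
Letting $\delta\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $E$ be the $c_0$-sum of the lattices $E_n$. Each $E_n$ is contractively complemented in $E$. So by Proposition \ref{prop:lattice} the space $E$ fails the BAP, and hence so does $E^*$. The space $E^*$ is the $\ell_1$-sum of the spaces $E_n^*$, each of which is isomorphic to an $L_1$-space. Lemma \ref{lem:factor}, applied to the projections onto finitely many summands, shows that $E^*$ has the AP. Hence $E$ has the AP as well.
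\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} C. A. Akemann and P. A. Ostrand, \emph{On a tensor product $C^*$-algebra associated with the free group on two generators}, J. Math. Soc. Japan 27 (1975), 589--599.

\bibitem{Bor} M. Borst, \emph{The CCAP for graph products of operator algebras}, arXiv:2211.07323.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{Cas} P. G. Casazza, \emph{Approximation properties}, Handbook of the geometry of Banach spaces, Vol. I, North-Holland, 2001, 271--316.

\bibitem{CF} M. Caspers and P. Fima, \emph{Graph products of operator algebras}, J. Noncommut. Geom. 11 (2017), 367--411.

\bibitem{Choi} M.-D. Choi, \emph{The full $C^*$-algebra of the free group on two generators}, Pacific J. Math. 87 (1980), 41--48.

\bibitem{DCH} J. De Canni\`ere and U. Haagerup, \emph{Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups}, Amer. J. Math. 107 (1985), 455--500.

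\bibitem{EL} E. G. Effros and E. C. Lance, \emph{Tensor products of operator algebras}, Adv. Math. 25 (1977), 1--34.

\bibitem{Enf} P. Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. 130 (1973), 309--317.

\bibitem{FJ} T. Figiel and W. B. Johnson, \emph{The approximation property does not imply the bounded approximation property}, Proc. Amer. Math. Soc. 41 (1973), 197--200.

\bibitem{God} G. Godefroy, \emph{A survey on Lipschitz-free Banach spaces}, Comment. Math. 55 (2015), 89--118.

\bibitem{Gre} F. P. Greenleaf, \emph{Invariant means on topological groups and their applications}, Van Nostrand, 1969.

\bibitem{Gro} A. Grothendieck, \emph{Produits tensoriels topologiques et espaces nucl\'eaires}, Mem. Amer. Math. Soc. 16 (1955).

\bibitem{H75} U. Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. 37 (1975), 271--283.

\bibitem{H79} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

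\bibitem{H16} U. Haagerup, \emph{Group $C^*$-algebras without the completely bounded approximation property}, J. Lie Theory 26 (2016), 861--887.

\bibitem{HKn} U. Haagerup and S. Knudby, \emph{The weak Haagerup property II: Examples}, Int. Math. Res. Not. IMRN (2015), 6941--6967.

\bibitem{HK} U. Haagerup and J. Kraus, \emph{Approximation properties for group $C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. 344 (1994), 667--699.

\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005), 711--775.

\bibitem{HX} J. Huang and R. Xu, \emph{Approximation properties and local matrix structure in noncommutative $L_p$-spaces}, arXiv:2611.40930.

\bibitem{Kal} N. J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. 55 (2004), 171--217.

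\bibitem{LdlS} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. 160 (2011), 71--116.

\bibitem{Liao} B. Liao, \emph{Approximation properties for $p$-adic symplectic groups and lattices}, arXiv:1509.04814.

\bibitem{OAI} OpenAI, \emph{A uniformly discrete counterexample to bounded approximation in Lipschitz-free spaces}, preprint, September 2026, github.com/openai/math.

\bibitem{Oz04} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004), 111--117.

\bibitem{Oz12} N. Ozawa, \emph{Examples of groups which are not weakly amenable}, Kyoto J. Math. 52 (2012), 333--344.

\bibitem{OP} N. Ozawa and S. Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010), 713--749.

\bibitem{Pow} R. T. Powers, \emph{Simplicity of the $C^*$-algebra associated with the free group on two generators}, Duke Math. J. 42 (1975), 151--156.

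\bibitem{PW} W. Pusz and S. L. Woronowicz, \emph{Functional calculus for sesquilinear forms and the purification map}, Rep. Math. Phys. 8 (1975), 159--170.

\bibitem{Rec} E. Reckwerdt, \emph{Weak amenability is stable under graph products}, J. Lond. Math. Soc. 96 (2017), 133--155.

\bibitem{RX} \'E. Ricard and Q. Xu, \emph{Khintchine type inequalities for reduced free products and applications}, J. Reine Angew. Math. 599 (2006), 27--59.

\bibitem{dlS} M. de la Salle, \emph{Analysis on simple Lie groups and lattices}, arXiv:2204.12381.

\bibitem{Smi} R. R. Smith, \emph{Completely bounded module maps and the Haagerup tensor product}, J. Funct. Anal. 102 (1991), 156--175.

\bibitem{Sz76} A. Szankowski, \emph{A Banach lattice without the approximation property}, Israel J. Math. 24 (1976), 329--337.

\bibitem{Sz81} A. Szankowski, \emph{$B(H)$ does not have the approximation property}, Acta Math. 147 (1981), 89--108.

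\bibitem{Was} S. Wassermann, \emph{On tensor products of certain group $C^*$-algebras}, J. Funct. Anal. 23 (1976), 239--254.

\bibitem{Yam} S. Yamagami, \emph{Geometric mean of states and transition amplitudes}, Lett. Math. Phys. 84 (2008), 123--137.

\bibitem{ZDT} Y. Zhao, Z. Dong and J. Tao, \emph{Maximal operator spaces need not be locally reflexive}, arXiv:2612.04769.

\end{thebibliography}
\end{document}
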